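\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{bigtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{The Calder\'on Problem for Beltrami Fields\\ with Metrics of Class $C^{2,\alpha}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

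\begin{document}
\maketitle

\begin{abstract}
Enciso and Valero proved that the boundary values of Beltrami fields of one frequency determine a simply connected real-analytic Riemannian $3$-manifold. We prove uniqueness for metrics of class $C^{2,\alpha}$, for every $\alpha>0$. The compact oriented manifold may have any topology, the frequency may be any nonzero real number, and the data are needed only on a small piece of the boundary. We build on the continuation of mixed Green kernels recently used to solve the smooth anisotropic Calder\'on problem. The key new step is a pointwise estimate for the map that transfers Beltrami fields from one metric to the other, which closes the argument with an arbitrarily small loss of regularity.
\end{abstract}

\tableofcontents

\section{Introduction}

Calder\'on \cite{Cal} asked whether electrical measurements at the surface of a body determine its conductivity. In geometric terms, the question is whether the Cauchy data of harmonic functions determine a compact Riemannian manifold. Enciso and Valero \cite{EV} posed the same question for Beltrami fields. These are the $1$-forms on an oriented Riemannian $3$-manifold that satisfy
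\begin{equation}\label{beltrami}
*du=\lambda u,\qquad \lambda\in\R\setminus\{0\}.
\end{equation}
They describe steady Euler flows and force-free magnetic fields. The answer in \cite{EV} is affirmative for simply connected real-analytic manifolds. Here we show that little more than two derivatives of the metric suffice.

\subsection{The anisotropic Calder\'on problem}

In dimension at least three, uniqueness for real-analytic metrics is due to Lee, Lassas, Taylor and Uhlmann \cite{LeeU,LasU,LTU}. Versions for differential forms appear in \cite{KLU,JW}; the latter paper also treats smooth metrics with harmonic curvature.

The scalar problem for general smooth metrics was solved, with local data, in a recent preprint of OpenAI \cite{OAI}. There a kernel that solves one equation in each variable is continued to the exterior of a shrinking tube around the diagonal, and is used to transfer solutions between the two metrics. C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{CFKU} simplified the argument and extended it to magnetic Schr\"odinger operators. They define the tubes by a negatively curved conformal metric, and estimate the kernel by integrating by parts on the product manifold. The metrics in both papers are smooth. We know of no published uniqueness theorem for \eqref{beltrami} beyond the analytic class.

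\subsection{Cauchy data of Beltrami fields}

Throughout, $0<\alpha<1$. The manifolds are smooth, compact, connected, oriented and three-dimensional, with nonempty boundary, and the metrics are of class $C^{2,\alpha}$ up to the boundary. An $L^2$ solution of \eqref{beltrami} has a tangential trace $u_t\in H^{-1/2}(\p M)$. This trace also records the flux through the boundary, since $du_t=\lambda(*u)_t$.

\begin{definition}
The \textbf{local Cauchy data} on an open set $\Gamma\subset\p M$ are
\[
\cC_\Gamma(M,g,\lambda):=\{u_t|_\Gamma\ :\ u\in L^2(M),\ *du=\lambda u,\ \supp du_t\subset\Gamma\}.
\]
\end{definition}

Thus we observe on $\Gamma$ the fields that are tangent to the rest of the boundary. The data on $\Gamma$ determine those on every smaller set, so we take $\Gamma$ connected. If $M$ is simply connected and $\lambda$ is not a singular value in the sense of \cite{EV}, then $\cC_{\p M}$ is the range of the normal-to-tangential map $\Sigma_\lambda$ of that paper, extended by continuity to $H^{-1/2}$. For other topologies we do not normalize the harmonic part of $u$.

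\subsection{Main results}

Let $\Gamma$ be a nonempty connected open subset of $\p M_1$, identified with an open subset of $\p M_2$ by an orientation-preserving diffeomorphism. We assume that, for one $\lambda\in\R\setminus\{0\}$,
\begin{equation}\label{data}
\cC_\Gamma(M_1,g_1,\lambda)\subset\cC_\Gamma(M_2,g_2,\lambda).
\end{equation}

\begin{bigtheorem}\label{thm:boundary}
If \eqref{data} holds, then near each point of $\Gamma$ the identification extends to a $C^{3,\alpha}$ local diffeomorphism under which $g_1$ and $g_2$ have the same derivatives of order at most two on $\Gamma$.
\end{bigtheorem}

\begin{bigtheorem}\label{thm:main}
If the $C^{2,\alpha}$ metrics $g_1,g_2$ satisfy \eqref{data}, there is an orientation-preserving $C^{3,\alpha}$ diffeomorphism $\Phi:M_1\to M_2$ with $\Phi|_\Gamma=\mathrm{id}$ and $\Phi^*g_2=g_1$.
\end{bigtheorem}

Theorem \ref{thm:main} contains the uniqueness theorem of \cite{EV}. It lowers the regularity from analytic to $C^{2,\alpha}$, and needs neither simple connectivity, nor full data, nor a spectral condition. Replacing $g$ by $\lambda^2g$, and reversing the orientations if $\lambda<0$, we assume from now on that $\lambda=1$.

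We prove Theorem \ref{thm:boundary} in Section \ref{sec:boundary}, with oscillating solutions in the manner of Kohn and Vogelius \cite{KV}. Section \ref{sec:reduction} reduces Theorem \ref{thm:main} to a local statement, following the scheme of \cite{OAI}. Section \ref{sec:kernel} constructs the transfer map. The mixed kernel, the extension criterion and the continuity argument in the radius come from \cite{OAI}. The negatively curved tubes and the two multipliers in Section \ref{sub:energy} come from \cite{CFKU}.

Three further ingredients make the proof work for Beltrami fields at this regularity. First, the components of a Beltrami field in a coframe of Beltrami fields have one more derivative than the field, so they serve as coordinates at no cost. This is an analogue of the quotients of scalar solutions used in \cite{CFKU}. Second, a doubly exponential choice of the radius $r$ of the tube lets us bound the transfer map by a negative power of the \emph{local} radius. Third, and this is the main point, we show in Section \ref{sec:metric} that any such bound forces the conformal classes to agree pointwise up to $O(r^{2+\alpha/2})$. Continuing the kernel requires only $O(r^2)$.

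\section{Boundary determination for metrics of finite regularity}\label{sec:boundary}

\subsection{Solving the Beltrami equation}

We use some standard facts. Beltrami fields are coclosed, so they are $C^{2,\alpha}$ in the interior and satisfy Schauder estimates. They solve $(dd^*+d^*d)u=u$, a system with scalar principal part and bounded lower order coefficients. Carleman estimates \cite[Ch.~VIII]{Hor} therefore give unique continuation from open sets and interior H\"older propagation of smallness. Extension by zero shows that a Beltrami field vanishes if $u_t$ vanishes on a nonempty open set. Finally, the forms with $u,du,d^*u\in L^2$ and with zero tangential trace, or zero normal trace, embed compactly in $L^2$ \cite{Pic}.

Let $H(\curl)$ be the space of $1$-forms with $u,du\in L^2$. Let $H_0(\curl)$ and $X$ be its subspaces defined by $u_t=0$ and by $du_t=0$, respectively. Put $P:=*d-1$. The next lemma is essentially due to Yoshida and Giga \cite{YG}.

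\begin{lemma}\label{lem:fredholm}
The operator $P$ is self-adjoint and Fredholm on the domain $H_0(\curl)+\ker d$, which has finite codimension in $X$.
\end{lemma}

\begin{proof}
By compactness, $Y:=*dH_0(\curl)$ is closed, and $Y^\perp=\ker d$. For $f=*dv$ with $v\in H_0(\curl)$, let $Sf$ be the projection of $v$ onto $Y$. Then $S$ is well defined, $*dSf=f$, and $S$ is symmetric by Stokes' theorem. It is compact, since elements of $Y$ are coclosed and tangent to the boundary. On the stated domain $*d=S^{-1}\oplus0$, which proves the first claim. If $u\in X$, then $*du$ is the sum of an element of $Y$ and a tangent harmonic field. The latter lies in a finite-dimensional space, and $u$ belongs to the domain when it vanishes.
\end{proof}

\begin{lemma}\label{lem:local}
In an interior chart, let $Q$ be a polynomial harmonic for the constant metric $g(z)$. For small $R$ there is a Beltrami field $u$ on $B(z,10R)$, linear in $Q$, whose coefficients satisfy
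\[
\|u(z+R\,\cdot)-\nabla Q\|_{C^2(B(0,10))}\le CR\|Q\|.
\]
The constant depends on the degree and is locally uniform in $z$.
\end{lemma}

\begin{proof}
With $\sigma:=(\sqrt{\det g}\,g^{-1})(z+R\,\cdot)$, the rescaled equation on $B(0,11)$ is $\curl u=\pm R\sigma u$. Solve $\dv(\sigma\nabla\phi)=0$ with boundary values $Q$. Then $\nabla\phi-\nabla Q=O(R)$ in $L^2$. For divergence-free $f$, let $Sf$ be the field with curl $f$ such that $\sigma Sf$ is orthogonal to all gradients. A Neumann series solves $u=\nabla\phi\pm RS(\sigma u)$, and gives $u-\nabla Q=O(R)$ in $L^2$. Interior estimates for $u-\nabla Q$ finish the proof.
\end{proof}

\subsection{Determining the $2$-jet of the metric at the boundary}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Fix coordinates $x'$ on a small patch of $\Gamma$. For $1\le k\le3$, the $k$-th derivative at time zero of the normal geodesic from $x'$ is a $C^{3-k,\alpha}$ function of $x'$. By the extension theorem for H\"older boundary jets, there is a $C^{3,\alpha}$ parametrization $(x',x_3)$ of a half-ball in $M_j$ with these normal derivatives. Then $\nabla_{\p_3}\p_3=O(x_3^{1+\alpha})$, and the proof of the Gauss lemma gives $(g_j)_{i3}=\delta_{i3}+O(x_3^{2+\alpha})$. We identify the two half-balls by these coordinates.

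Choose a nonempty open set $\Gamma_0\Subset\Gamma$ away from the patch. Suppose a form on $M_1$ is orthogonal to $Pu$ for all smooth $u$ with $\supp u_t\subset\Gamma_0$. It is then a Beltrami field with zero trace on $\Gamma_0$, so it vanishes. By Lemma \ref{lem:fredholm} there is thus a finite-dimensional space $F$ of smooth $1$-forms supported in $\Gamma_0$ such that $P$ maps $X_1^F$ onto $L^2$, where
\[
X_j^F:=\{u\in H(\curl,M_j):du_t\in dF\}.
\]
On $X_2^F$ the operator $P$ is Fredholm, and the trace on $\Gamma_0$ is injective on its kernel. Hence
\begin{equation}\label{apriori}
\|e\|_{H(\curl)}\lesssim\|Pe\|_{L^2}+\|e_t\|_{H^{-1/2}(\Gamma_0)},\qquad e\in X_2^F.
\end{equation}

Take constant tangential covectors $\xi,c'$ with $\xi\wedge c'\ne0$. Let $|\xi|_j$ and $dS_j$ be the length and area form induced by $g_j$ on $\Gamma$. Put
\[
\varphi_j:=i\xi\cdot x'-|\xi|_jx_3,\qquad \zeta_j:=i\xi-|\xi|_j\,dx_3.
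\]
On $\Gamma$ we have $\zeta_j\wedge*_j\zeta_j=0$, so $*_j\zeta_j$ is divisible by $\zeta_j$. Scaling the quotient and adding a multiple of $\zeta_j$, we find a covector $c_j(x')$ with tangential part $c'$, and a function $k_j(x')$, such that $\zeta_j\wedge c_j=k_j*_j\zeta_j$ on $\Gamma$. The tangential part of this identity shows that $k_j|\xi|_j\,dS_j$ is nonzero and independent of $j$. For a cutoff $a$ supported in the half-ball and large $\tau$, set
\[
u_j^0:=\tau^{-1/2}\big[d(ak_je^{\tau\varphi_j})+ac_je^{\tau\varphi_j}\big].
\]
Then $\|u_j^0\|_{L^2}=O(1)$ and $\|Pu_j^0\|_{L^2}=O(\tau^{-1})$, and $d(u_j^0)_t$ is independent of $j$.

Choose $e_1\in X_1^F$ of norm $O(\tau^{-1})$ so that $u_1:=u_1^0+e_1$ is a Beltrami field. By \eqref{data}, some Beltrami field $u_2=u_2^0+e_2$ with $e_2\in X_2^F$ has the same trace on $\Gamma$. By \eqref{apriori}, $e_2$ also has norm $O(\tau^{-1})$. Comparing traces, we see that $\tau^{-1/2}d(a(k_1-k_2)e^{i\tau\xi\cdot x'})\to0$ in $H^{-1/2}$. Hence $k_1=k_2$, and $|\xi|_1dS_1=|\xi|_2dS_2$ for all $\xi$. The two $2\times2$ boundary metrics therefore have the same adjugate, so they are equal. We may now take $u_1^0=u_2^0$.

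Along a subsequence, $\tau e_j$ converges weakly to some $U_j\in X_j^F$. The $U_j$ are Beltrami fields with equal traces on $\Gamma$. Subtracting $U_j/\tau$ from $u_j$, we may assume $\tau e_j\rightharpoonup0$. Away from $\Gamma\cap\supp a$, the $\tau u_j$ are Beltrami fields in the half-ball, locally bounded in $L^2$ and tangent to the boundary. By compactness they tend to zero locally in $L^2$ there, and so do the $\tau e_j$. In particular $\|x_3e_j\|_{L^2}=o(\tau^{-1})$ on a slightly smaller half-ball. Let $\chi$ be a cutoff equal to one near $\supp a$. Stokes' theorem for $\chi u_1\wedge(\bar u_2-\bar u_1)$ gives
\[
\int\chi\,u_1\wedge(*_1-*_2)\bar u_2=\int d\chi\wedge u_1\wedge(\bar u_1-\bar u_2)=o(\tau^{-2}).
\]
Suppose that $g_1-g_2=x_3^nH(x')+O(x_3^{n+\alpha})$ with $n\in\{1,2\}$. The tensor $H$ is tangential. Multiply the last identity by $\tau^n$ and let $\tau\to\infty$. The terms containing $e_1$ or $e_2$ tend to zero, and we obtain
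\[
\int_\Gamma|ak_1|^2|\xi|^{-n-1}\big(|\xi|^2\tr H-H(\xi^\sharp,\xi^\sharp)\big)\,dS=0.
\]
As $a$ and $\xi$ are arbitrary, $H$ equals $\tr H$ times the boundary metric. Taking traces gives $H=0$. We apply this with $n=1$ and then with $n=2$.
\end{proof}

\section{Reducing the problem to a local statement}\label{sec:reduction}

By Theorem \ref{thm:boundary}, we can attach to both manifolds the same connected cap $E_0=\{-\beta(x')<x_3<0\}$, where $\beta\ge0$ is a small smooth bump function. This gives manifolds $\tilde M_j$ with $C^{2,\alpha}$ metrics that agree on $E_0$. Fix balls $O,O'\Subset E_0$ with disjoint closures, and let $N_j$ be the interior of $\tilde M_j$ with $\overline{O'}$ removed. From now on all fields are real.

\subsection{The Green kernels}

\begin{lemma}\label{lem:green}
There are bounded symmetric operators $G_j$ on $L^2(\tilde M_j)$, with range in $X$, such that:
\begin{enumerate}
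\item $PG_jf=f$ outside $\overline{O'}$;
\item $G_jP\phi=\phi$ if $\phi\in H(\curl)$ has compact support in $N_j$;
\item $G_1f=G_2f$ on $E_0$ if $f\in L^2(E_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_k$ be a basis of the kernel of the operator in Lemma \ref{lem:fredholm}, and let $P^{-1}$ be its inverse on the orthogonal complement. By unique continuation there is a dual family $f_k\in C_c^\infty(O')$. Put $\pi f:=f-\sum\langle f,v_k\rangle f_k$. Then $G_j:=\pi^*P^{-1}\pi$ has the first two properties.

Let $f\in L^2(E_0)$. By \eqref{data}, we can replace $G_1f|_{M_1}$ by a Beltrami field on $M_2$ with the same trace on $\Gamma$, and obtain an element of $X(\tilde M_2)$. It differs from $G_2f$ by an element of
\[
\mathcal N:=\{v\in X(\tilde M_2):Pv\text{ is a combination of the }f_k\text{ of the two manifolds}\},
\]
which has finite dimension. The symmetric operator $G_1-G_2$ on $L^2(E_0)$ therefore has the form $\sum c_{kl}\,n_k\langle n_l,\cdot\rangle$, with $n_k\in\mathcal N$ and $c_{kl}=c_{lk}$. Adding this sum to $G_2$ gives the third property and preserves the others.
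\end{proof}

Off the diagonal of $N_j\times N_j$, the kernel $G_j(x,y)$ is a Beltrami field in each variable. Interior estimates in both variables, and the second property, give
\begin{equation}\label{green}
|G_j(x,y)|\lesssim\operatorname{dist}(x,y)^{-3},\qquad u(x)=\int G_j(x,\cdot)\wedge d\chi\wedge u.
\end{equation}
The bound is locally uniform. The identity holds if $\chi\in C_c^1(N_j)$ equals one near $x$ and $u$ is a Beltrami field near $\supp\chi$.

\begin{lemma}\label{lem:runge}
Given Beltrami fields defined near finitely many distinct points $x_i\in N_j$, there is $f\in C_c^\infty(O)$, vanishing near these points, such that $G_jf$ has the same $1$-jets there. In particular, the values $G_jf(x_i)$ can be prescribed freely.
\end{lemma}

\begin{proof}
Let $\ell$ be a linear functional of the jets that annihilates all such $G_jf$. Then $y\mapsto\ell(G_j(\cdot,y))$ vanishes on $O\setminus\{x_i\}$, hence on $N_j\setminus\{x_i\}$. By \eqref{green}, $\ell$ annihilates all local Beltrami fields. The last claim follows from Lemma \ref{lem:local} with $Q$ linear.
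\end{proof}

\subsection{Coframes of Beltrami fields}\label{sub:frames}

Let $\theta^1,\theta^2,\theta^3$ be a local coframe of Beltrami fields; repeated indices are summed. Then $u=b_a\theta^a$ is a Beltrami field if and only if $db_a\wedge\theta^a=0$. Applying $d$ gives $db_a\wedge*\theta^a=0$ as well. Thus the equation says that $S:=db_a\otimes\theta^a$ is symmetric and trace-free. In coordinates this reads
\begin{equation}\label{system}
\nabla b(x)\in V(x),\qquad\text{or}\qquad\Pi\nabla b=0,
\end{equation}
where $V(x)\subset\R^{3\times3}$ has dimension five and $\Pi(x)$ is the orthogonal projection onto $V(x)^\perp$. Constants are solutions, and by Lemma \ref{lem:local} the gradients of local solutions fill $V(x)$.

For an arbitrary function $b$, the expression $g^{il}\p_l(S_{ik}-S_{ki})+\p_k(g^{il}S_{il})$ equals $\theta^a_kg^{il}\p_i\p_lb_a$ plus first order terms. Hence there is a first order operator $\mathcal B$ with
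\begin{equation}\label{second}
Lb:=\mathcal B(\Pi\nabla b)=g^{il}\p_i\p_lb+B^i\p_ib,
\end{equation}
all coefficients being at least $C^{1,\alpha}$. By Schauder theory, \emph{solutions of \eqref{system} are of class $C^{3,\alpha}$}.

A complex matrix $(\beta_a\zeta_i)$ of rank one belongs to $V\otimes\C$ exactly when $\zeta$ is null and $\beta_a\theta^a$ is parallel to $\zeta$. So $V$ determines $\gamma:=(\det g)^{-1/3}g$, and it determines the coframe up to a common scalar factor. The pointwise map $(\theta,g)\mapsto V$ is equivariant for a transitive action of $GL_3\times GL_3$, so it has constant rank. Consequently $\gamma$ is locally a smooth function of $\Pi$. Multiplying $L$ by a function, we take its principal coefficients to be $\gamma^{il}$.

Sections \ref{sec:kernel} and \ref{sec:metric} are devoted to the following result.

\begin{proposition}\label{prop:local}
Identify charts of $N_1$ and $N_2$, preserving orientation, with a ball $\Omega\subset\R^3$ centered at $0$. Put
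\[
Z:=\{x_3\ge|x'|^2\},\qquad E:=\Omega\setminus Z.
\]
For $j=1,2$, let $\theta_j$ be a coframe of $g_j$-Beltrami fields on $\Omega$, and let $b_j^1,\dots,b_j^5$ be solutions of the corresponding system \eqref{system} whose gradients form a basis of $V_j$. Suppose that $g_j,\theta_j,b_j^\mu$ are independent of $j$ on $E$, and that $G_1=G_2$ on $E\times E$ off the diagonal. Suppose also that $g_j(0)=I$, that $b_1^1=b_2^1$ on all of $\Omega$, and that $\nabla b_j^1$ is invertible. Then $g_1=g_2$ near $0$.
\end{proposition}

\subsection{Constructing the isometry}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:local}]
Consider the orientation-preserving isometries $\Phi$ between open subsets of $N_1$ and $N_2$ such that $\Phi^*G_2f=G_1f$ for all $f\in C_c^\infty(O)$. By Lemma \ref{lem:runge}, they agree on overlaps and their union is injective. Let $U$ be the component of the domain of this union that contains $E_0\setminus\overline{O'}$, where $\Phi$ is the identity. Unique continuation in the second variable gives $(\Phi\times\Phi)^*G_2=G_1$ on $U\times U$ off the diagonal.

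Suppose $U\ne N_1$. There is a small coordinate ball $B\subset U$ whose boundary contains a point $p\in N_1\setminus U$. As $\Phi$ is Lipschitz on $B$, it has a limit $q\in\tilde M_2$ at $p$. Along a sequence, $d\Phi$ converges to a linear isometry. By injectivity, $q\notin\overline{O'}$.

The fields $G_2f$ are tangent to $\p\tilde M_2$ and continuous up to it. Indeed, reflection in the coordinates of Section \ref{sec:boundary} gives a solution of $*du=\pm u$, $d^*u=0$ for a Lipschitz metric, and such a solution is in $W^{1,n}_{\rm loc}$ for every finite $n$. If $q\in\p\tilde M_2$, all the values $G_1f(p)$ would lie in a plane, contrary to Lemma \ref{lem:runge}. Hence $q\in N_2$.

By the same lemma, eight fields $G_2f$ provide $\theta_2$ and $b_2^1,\dots,b_2^5$ near $q$, with $\nabla b_2^1(q)$ invertible. The fields $G_1f$ with the same sources provide $\theta_1$ and $b_1^\mu$ near $p$, with the same properties. Use $b_1^1$ and $b_2^1$ as coordinates. They are $C^{3,\alpha}$, so the metrics remain $C^{2,\alpha}$, and $\Phi$ becomes the identity on $B$ near $p$. After a common affine change of coordinates and a common quadratic one, Proposition \ref{prop:local} applies. Thus $g_1=g_2$ near $p$, and $G_1f=G_2f$ there by unique continuation. This contradicts $p\notin U$.

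So $U=N_1$, and exchanging the indices produces the inverse of $\Phi$. Since $\Phi$ fixes the cap, it restricts to an isometry between the interiors of $M_1$ and $M_2$, which extends to their metric completions. The transformation law of the Christoffel symbols shows that the extension is $C^{3,\alpha}$ up to the boundary. Finally, $\Phi|_\Gamma$ and the given identification are isometric embeddings of the connected surface $\Gamma$ into $\p M_2$. They agree on $\{\beta>0\}$, hence everywhere.
\end{proof}

\section{Continuing the mixed Green kernel}\label{sec:kernel}

We now work in the setting of Proposition \ref{prop:local}, with $\Omega$ small. Put
\[
h:=\Pi_1-\Pi_2,\qquad w:=(b_1^\mu-b_2^\mu)_{\mu=1}^5.
\]
Then $h\in C^{2,\alpha}$ and $w\in C^{3,\alpha}$ vanish on $E$. By Section \ref{sub:frames}, for $k=0,1$,
\begin{equation}\label{compare}
\sum_{i\le k}|\nabla^i(\gamma_1-\gamma_2)|\lesssim\sum_{i\le k}|\nabla^ih|\lesssim\sum_{i\le k}|\nabla^{i+1}w|.
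\end{equation}

A \emph{joint solution} is a continuous kernel which is a $g_1$-Beltrami field in $x$ and a $g_2$-Beltrami field in $y$. We identify it with its matrix in the coframes $\theta_1(x),\theta_2(y)$. It solves the elliptic system $(L_1^x+L_2^y)K=0$, so it satisfies interior estimates and unique continuation on the product. The \emph{mixed Green kernel} is the joint solution defined off the diagonal by
\[
K:=G_1\quad\text{on }\Omega\times E,\qquad K:=G_2\quad\text{on }E\times\Omega.
\]

\subsection{Extending joint solutions across a hypersurface}

We first prove the criterion of \cite[Proposition 3.3]{OAI} for our systems. The use of doubly orthogonal bases is classical; see \cite{Zer}. Let $E_j,V_j'\Subset D_j\Subset\Omega$ be nonempty open sets, with $D_j$ connected. We say that they have \emph{exponent} $\omega_j\in(0,1)$ if every $g_j$-Beltrami field in $L^2(D_j)$ satisfies
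\[
\sup_{V_j'}|u|\le C\|u\|_{L^2(E_j)}^{1-\omega_j}\|u\|_{L^2(D_j)}^{\omega_j}.
\]

\begin{lemma}\label{lem:cross}
Let $K$ be a bounded joint solution on $(D_1\times E_2)\cup(E_1\times D_2)$. If $\omega_1+\omega_2<1$, there is a joint solution on $V_1'\times V_2'$ that equals $K$ on $(V_1'\cap E_1)\times(V_2'\cap E_2)$.
\end{lemma}

\begin{proof}
Restriction of Beltrami fields from $L^2(D_1)$ to $L^2(E_1)$ is injective. By interior estimates it is a product of arbitrarily many Hilbert--Schmidt operators. So there is an orthonormal basis $e_n$ of these fields which is orthogonal in $L^2(E_1)$, with norms $\sigma_n>0$ there, and $\sum\sigma_n^\delta<\infty$ for every $\delta>0$. For $y\in E_2$ we have $K(\cdot,y)=\sum e_n\otimes c_n(y)$, where
\[
c_n(y)=\langle K(\cdot,y),e_n\rangle_{D_1}=\sigma_n^{-2}\langle K(\cdot,y),e_n\rangle_{E_1}.
\]
The last expression extends $c_n$ to a Beltrami field on $D_2$. We have $\|c_n\|_{L^2(E_2)}\lesssim1$ and $\|c_n\|_{L^2(D_2)}\lesssim\sigma_n^{-1}$. On $V_1'\times V_2'$ the terms of the series are thus $O(\sigma_n^{1-\omega_1-\omega_2})$.
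\end{proof}

\begin{lemma}\label{lem:three}
Let $\phi$ be smooth, and let $(z,\phi)$ be coordinates centered at a point. Suppose that at this point, for a $C^2$ metric conformal to $g_j$,
\begin{equation}\label{hormander}
\Hess\phi(\nabla\phi,\nabla\phi)+\Hess\phi(a,a)>0\qquad\text{if }a\perp\nabla\phi,\ |a|=|\nabla\phi|.
\end{equation}
Let $\delta$ be small and $0<s_\pm\ll\delta^2$. Then we can achieve an exponent $\omega_j<s_+/(s_++s_-)$ with
\[
D_j=\{|z|<\delta,\ -s_-<\phi<2s_+\},\qquad E_j\Subset D_j\cap\{\phi>s_+\},
\]
and with $V_j'$ a connected neighborhood of a segment of $\{z=0\}$ joining the origin to $E_j$.
\end{lemma}

\begin{proof}
For small $c>0$, the weight $\tilde\phi:=\phi-c(\phi^2+|z|^2)$ satisfies \eqref{hormander} near the origin. Hence \cite[Theorem 8.3.1]{Hor} gives
\[
\tau^3\|e^{\tau\tilde\phi}v\|^2+\tau\|e^{\tau\tilde\phi}\nabla v\|^2\lesssim\|e^{\tau\tilde\phi}L_jv\|^2
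\]
for large $\tau$ and $v$ supported there. Apply it to a solution times a cutoff in $C_c^\infty(D_j)$ which equals one on $\{|z|\le\delta/2,\ -s_-+\eta\le\phi\le s_++\eta\}$ and vanishes for $\phi\ge s_++2\eta$. Let $E_j$ contain the top layer of the cutoff and the end of the segment, which we place at $\phi=s_++\eta/2$.

Up to $O(\eta)$, we have $\tilde\phi\le s_+-cs_+^2$ on the top layer, $\tilde\phi\le-s_--cs_-^2$ on the other layers, and $\tilde\phi\ge0$ near the segment. Optimizing in $\tau$ and using interior estimates gives an exponent that tends, as $\eta\to0$, to
\[
\frac{s_+-cs_+^2}{(s_+-cs_+^2)+(s_-+cs_-^2)}<\frac{s_+}{s_++s_-}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:levi}
Let $\varphi(x,y)$ be $C^2$ and vanish at a point. Give the factors $C^2$ metrics conformal to $g_1$ and $g_2$, and suppose that $|\nabla_x\varphi|=|\nabla_y\varphi|=1$ at that point. Put $X_0:=(\nabla_x\varphi,-\nabla_y\varphi)$, and suppose that there
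\begin{equation}\label{levi}
\Hess\varphi(X_0,X_0)+\Hess\varphi\big((a,b),(a,b)\big)>0
\end{equation}
for all unit vectors $a\perp\nabla_x\varphi$ and $b\perp\nabla_y\varphi$. Then a joint solution given on $\{\varphi>0\}$ near the point extends to a neighborhood of it.
\end{lemma}

\begin{proof}
Choose coordinates $x=(x',s)$, $y=(y',t)$, normal to first order, in which $d\varphi=ds+dt$ at the origin. On $\{t=-s\}$, write the quadratic part of $\varphi$ as
\[
qs^2+s\ell_1(x')+s\ell_2(y')+Q(x',y').
\]
By \eqref{levi}, $Q+q|x'|^2>0$ when $|x'|=|y'|\ne0$. Finsler's lemma on pairs of quadratic forms gives $q_1+q_2=q$ and $c>0$ such that $Q+q_1|x'|^2+q_2|y'|^2\ge4c(|x'|^2+|y'|^2)$ everywhere. The functions
\begin{align*}
\phi_1&:=s+(q_1-c)s^2+s\ell_1(x')-(q_1-2c)|x'|^2,\\
\phi_2&:=t+(q_2-c)t^2-t\ell_2(y')-(q_2-2c)|y'|^2
\end{align*}
satisfy \eqref{hormander}. The Hessian of $\varphi-\phi_1-\phi_2$ is positive definite on $\{t=-s\}$. Thus $\{\phi_1+\phi_2\ge0\}\setminus\{0\}\subset\{\varphi>0\}$ near the origin.

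Lemma \ref{lem:three}, with the same $s_+=s_-$ in both factors, gives $\omega_1,\omega_2<1/2$ and a cross whose closure lies in $\{\varphi>0\}$. Apply Lemma \ref{lem:cross}. By unique continuation along the product of the two segments, the resulting joint solution agrees with the given one on $\{\varphi>0\}$ near the origin.
\end{proof}

\subsection{Shrinking the tubes}

Fix a smooth convex nonincreasing function $\iota$ on $(1,\infty)$ that vanishes on $[2,\infty)$ and tends to $+\infty$ at $1$. For $t\in\R$ and $\e>0$, define $\psi:\R\to(1,\infty)$ and the radius $r$ by
\begin{equation}\label{profile}
s=t+e^{-\psi(s)/2}+\iota(\psi(s))-\e\log\psi(s),\qquad r:=e^{-\psi}.
\end{equation}
We regard both as functions on $\R^3$ through $s=x_3$. The function $\psi$ is decreasing and convex. It increases when $t$ increases or $\e$ decreases, and $r(s)\to0$ as $\e\to0$ if $s<t$. Where $\psi\ge2$ we have
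\begin{equation}\label{derivatives}
|\psi'|=\big(\tfrac12r^{1/2}+\e/\psi\big)^{-1},\qquad\psi''=\big(\tfrac14r^{1/2}+\e/\psi^2\big)|\psi'|^3,
\end{equation}
and therefore
\begin{equation}\label{psi}
|\psi'|\le2r^{-1/2},\qquad\frac{\psi'^2}{\psi}\le\psi''\le\frac{\psi'^2}2,\qquad\min\Big(|\psi'|,\frac{\psi''}{|\psi'|}\Big)\ge\frac1{r^{1/2}+\e}.
\end{equation}
In particular $r$, $\psi'$ and $\psi''$ change by factors close to one over distances $\ll r^{1/2}$. Implicit constants will not depend on $t$ or $\e$. We always take $\e$, and $t$ when it is positive, small compared with the constants already fixed.

Let $\kappa$ be small. Let $\gamma$ be a metric on $\R^3$, equal to $\gamma_2$ on $B(0,\kappa/2)$ and Euclidean outside $B(0,\kappa)$, with $|\nabla\gamma|\lesssim1$ and $|\nabla^2\gamma|\lesssim\kappa^{-1}$. The curvature of $\hat g:=r^{-2}\gamma$ on a plane $\pi$ is given by
\begin{equation}\label{curvature}
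r^{-2}\Sec_{\hat g}=\Sec_\gamma-\psi''|dx_3|_\pi^2-\psi'^2|dx_3|_{\pi^\perp}^2-\psi'\tr_\pi\Hess_\gamma x_3.
\end{equation}
For $|t|\le\kappa$ we have $r^{1/2}\le3\kappa$ on $\{x_3\le\kappa\}$. By \eqref{psi}, we can fix $\kappa$ so that $-C\le\Sec_{\hat g}\le-c\psi''r^2$ there. Elsewhere $\gamma$ is flat and $\Sec_{\hat g}\le0$. Since $\psi>1$, the metric $\hat g$ is complete. By the Cartan--Hadamard theorem, its distance $\hat d$ is $C^2$ off the diagonal, and
\begin{equation}\label{index}
\Hess\hat d\big((a,b),(a,b)\big)=\int\big(|J'|^2-\Sec_{\hat g}|J|^2\big).
\end{equation}
Here $J$ is the Jacobi field along the joining geodesic whose end values are the normal parts of $a$ and $b$.

Fix a small $c_0>0$, and then a much smaller $s_\sharp\ll\kappa^2$. Put
\[
Z_0:=Z\cap\{x_3\le s_\sharp\},\qquad\Omega_0:=\{|x|<\kappa/4,\ x_3<2s_\sharp\}.
\]
We call $(t,\e)$ \emph{admissible} if
\begin{equation}\label{admissible}
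|h|+r|\nabla h|\le c_0\psi''r^2\qquad\text{on }Z_0.
\end{equation}
We call it \emph{attainable} if it is the end of a path of admissible pairs, starting with $t=-s_\sharp$, along which $t$ does not decrease and $\e$ does not increase.

\begin{lemma}\label{lem:start}
If $-s_\sharp\le t\le\e$, then \eqref{admissible} holds with $c_0/2$ in place of $c_0$. If $\e\le t$, the same is true at the points with $x_3\ge2t$.
\end{lemma}

\begin{proof}
In both cases \eqref{profile} gives $r^{1/2}\ge\max(x_3/2,\e)$, since $\log\psi\ge2$. By \eqref{derivatives}, $\psi''r^2\gtrsim r\gtrsim x_3^2$. On the other hand $|h|\lesssim x_3^{2+\alpha}$ and $|\nabla h|\lesssim x_3^{1+\alpha}$. It suffices to take $s_\sharp^\alpha\ll c_0$.
\end{proof}

\begin{proposition}\label{prop:continue}
There is $A\ge2$ such that, for each attainable pair, $K$ extends to a joint solution on $\Omega_0^2\cap\{\hat d>A\}$. The extension for $(t,\e)$ restricts to that for $(t',\e')$ if $t'\le t$ and $\e'\ge\e$.
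\end{proposition}

\begin{proof}
Let $F:=Z\cap\{s_\sharp\le x_3\le2s_\sharp\}$. Smallness propagates from a ball in $E$ to a connected neighborhood of $F$ containing that ball, inside a domain whose closure misses $0$, with some exponent $\omega_2<1$. At the origin apply Lemma \ref{lem:three} to $\phi=e^{-\mu x_3}-1$, with $\mu$ large and $s_+\ll s_-$, so that $\omega_1<1-\omega_2$. Lemma \ref{lem:cross} and unique continuation in each variable extend $K$ near $\{0\}\times F$. In the same way it extends near $F\times\{0\}$.

For fixed $\eta>0$, the distance $\hat d$ is uniformly bounded on $(Z\cap\{\eta\le x_3\le2s_\sharp\})^2$ when $t\le\eta/2$. It is also bounded on $Z_0^2$ when $t=-s_\sharp$. For large $A$, therefore, $K$ is already defined on $(\Omega_0^2\setminus Z_0^2)\cap\{\hat d>A/2\}$, and there is nothing more to prove when $t=-s_\sharp$. Any further extension to $\{\hat d>A\}$ is unique, because we can leave $Z_0^2$ by moving $x$ away from $y$ along their geodesic.

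Now follow a path of admissible pairs. The domains increase along it, so by uniqueness the set of pairs for which $K$ extends is closed. To see that it is open, we check \eqref{levi} for $\varphi=\hat d-A$ at its zeros in $Z_0^2$.

First use $\hat g$ in both factors. By \eqref{index}, the first term of \eqref{levi} vanishes. The second is at least $c\psi''r^2$, evaluated at $x$, as one sees by integrating over the first unit of the geodesic. Also $\Hess\hat d$ is bounded: it is nonnegative, and $J$ can be compared with a field supported within unit distance of the ends. Next replace the metric of the first factor by $r^{-2}\gamma_1$, times the constant that makes $|\nabla_x\varphi|=1$. Measured by $\hat g$, this changes the metric and the connection at $x$ by $O(|h|+r|\nabla h|)$. So \eqref{admissible} implies \eqref{levi} if $c_0$ is small, independently of $A$.

Lemma \ref{lem:levi} gives local extensions. By unique continuation from $\{\hat d>A\}$, they agree with one another on a thin collar. They also agree there with the values outside $Z_0^2$, since we can reach $\{\hat d>A\}$ while keeping fixed a variable that lies outside $Z_0$. Thus $K$ extends near the compact set $Z_0^2\cap\{\hat d\ge A\}$, which proves openness.
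\end{proof}

\subsection{A polynomial bound for the transfer map}\label{sub:energy}

From now on $(t,\e)$ is attainable and $t\ge0$. Put $C_1:=20A$ and fix a sufficiently small $s_*\ll s_\sharp$. If $x_3\le s_*$ and $|x-y|\le10r(x)^{9/10}$, then $\hat d(x,y)$ equals $|x-y|/r(x)$ up to a factor close to one.

Let $x\in Z$ with $x_3\le s_*$, and let $b$ solve $\Pi_2\nabla b=0$ on a small ball $B(x,R)$ with $R\ge C_1r(x)$. Define $Tb(x)\in\R^3$ by
\[
(Tb)_a(x)\,\theta_1^a(x):=\int K(x,\cdot)\wedge d\chi\wedge b_a\theta_2^a,
\]
where $\chi\in C_c^\infty(B(x,R))$ equals one on $B(x,C_1r(x)/2)$. The product of two Beltrami fields is closed, so the choice of $\chi$ is irrelevant. For $x\in E$ we put $Tb(x)=b(x)$, which agrees with this formula by \eqref{green}. Then $\Pi_1\nabla Tb=0$. Put $D:=T-\mathrm{Id}$. Unique continuation from $x\in E$ gives
\begin{equation}\label{transfer}
D(\text{constant})=0,\qquad Db_2^\mu=w^\mu,\qquad K(x,y)=\big(TG_2(\cdot,y)\big)(x)\ \text{ if }|x-y|>C_1r(x).
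\end{equation}
Let $\|D\|_{x,R}$ be the supremum of $|Db(x)|$ over the solutions with $|b|\le1$ on $B(x,R)$, and set
\[
m(s,R):=\sup_{x\in Z,\ x_3\le s}\|D\|_{x,R},\qquad\sM:=\sup_{x\in Z,\ x_3\le s_*}\|D\|_{x,r(x)^{9/10}}.
\]
The number $\sM$ is finite, but we do not yet control its dependence on $(t,\e)$.

\begin{proposition}\label{prop:poly}
There are $N$ and $r_*>0$ such that
\[
m(s,C_1r(s))\lesssim(1+\sM)\,r(s)^{-N}\qquad\text{if }s\ge0\text{ and }r(s)\le r_*.
\]
\end{proposition}

\begin{proof}
Points with $r(x)^{9/10}\le r(s)$ are covered by $\sM$, and at the others $r(x)\ge r(s)^{10/9}$. So it suffices to bound $\|D\|_{x,C_1r_0}$ by $C(1+\sM)r_0^{-N}$ when $x\in Z$, $x_3=s_0$ and $r_0:=r(s_0)\le r_*$. We write $o(1)$ for quantities that are small when $r_*$ and $\e$ are small.

\emph{Step 1: widening the tube away from $s_0$.} Write $\psi_0=\psi(s_0)$ and $\psi_0'=\psi'(s_0)$, and let $\ell$ be the tangent line to $\psi$ at $s_0$. Put
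\[
\tilde\psi:=\tfrac12(\psi+\ell),\qquad\tilde r:=e^{-\tilde\psi}\ge r,\qquad I:=\{\ell\ge\psi/2\}.
\]
By \eqref{psi}, $\log\psi$ is convex where $\psi\ge2$. So if $\ell=\psi_0(1+u)$ with $u>-1$, then $\psi\ge\psi_0e^u$. On the interval $I$ it follows that $-1<u<2$ and $\psi_0/e\le\psi\le6\psi_0$. In particular $I\subset(-s_*/2,s_*/2)$, by \eqref{profile}.

Since $0\le(1/|\psi'|)'\le1/2$, we have $|\psi_0'|\lesssim\psi|\psi'|$ on $I$. Moreover $|\tilde\psi'|=o(\psi'')$ there. Indeed, if $r^{1/2}\ge\e/\psi$, then $\psi''\gtrsim1/r$, while $|\tilde\psi'|\lesssim\psi r^{-1/2}$. Otherwise $|\psi'|\gtrsim\psi/\e\gtrsim|\psi_0'|$, and \eqref{psi} applies.

Let $\tilde g_j:=\tilde r^{-2}\gamma_j$, and let $\rho$ be the local distance function of $\tilde g_2$. We work in
\[
\mathcal R:=\{(x,y)\in\Omega_0^2:\ x_3\in I,\ |x-y|\le5r(x)^{9/10},\ \rho\ge2A\}\subset\{\hat d>A\}.
\]
At the ends of $I$ we have $\tilde r=r^{3/4}$, so $\mathcal R$ stays away from them. Put $\varkappa:=\psi''\tilde r^2$ and $\Theta:=(\psi\psi'\tilde r)^2$, both evaluated at $x$. By \eqref{curvature}, we have $-C\Theta\le\Sec_{\tilde g_2}\le-c\varkappa$ along the geodesic from $x$ to $y$. Since $\rho\tilde r\lesssim r^{9/10}$, \eqref{psi} gives
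\begin{equation}\label{sizes}
\varkappa\le\Theta,\qquad\rho^2\Theta=o(1),\qquad\rho^2\Theta^2+\tilde r^2=o(\varkappa).
\end{equation}
In the rest of the proof, norms, derivatives and volume refer to $\tilde g_2\oplus\tilde g_2$.

\emph{Step 2: a multiplier tangent to the level sets of $\rho$.} Let $v:=(\tilde r(x)\tilde r(y))^{1/2}K$, $p:=\nabla_xv$ and $q:=\nabla_yv$. We compare $p$ and $q$ by parallel transport, and sum products over the matrix entries. By \eqref{second} and the conformal transformation law of the Laplacian,
\begin{equation}\label{veq}
|\Delta^x_{\tilde g_1}v|\lesssim\tilde r|p|+\Theta|v|,\qquad|\Delta^y_{\tilde g_2}v|\lesssim\tilde r|q|+\Theta|v|.
\end{equation}
Consider the indefinite form $\mathcal Q:=|d_x\rho|_{\tilde g_1}^{-2}\tilde g_1^{-1}\oplus(-\tilde g_2^{-1})$, for which $\mathcal Q(d\rho,d\rho)=0$. By \eqref{admissible}, it differs from the parallel form $\tilde g_2^{-1}\oplus(-\tilde g_2^{-1})$ by $O(c_0\varkappa)$, together with its first derivatives. Put
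\[
Y:=\mathcal Q\,d\rho,\qquad\mathcal J:=(Yv)\,\mathcal Q\,dv-\tfrac12\mathcal Q(dv,dv)\,Y,\qquad W:=(\rho-2A)_+^k,
\]
where $k$ is a large fixed integer. Direct differentiation gives
\begin{align*}
\dv(W\mathcal J)=W'(Yv)^2+W\Big[&\Hess\rho\big((p,-q),(p,-q)\big)+(Yv)\dv(\mathcal Q\,dv)\\
&-\tfrac12(\dv Y)\,\mathcal Q(dv,dv)+O(c_0\varkappa|dv|^2)\Big].
\end{align*}
Let $\perp$ denote components normal to the geodesic. By \eqref{index} and $\varkappa\rho^2\le1$, the Hessian term is at least $c(|p^\perp+q^\perp|^2/\rho+\varkappa\rho|q^\perp|^2)$. The remaining component of $p+q$ is $-Yv+O(c_0\varkappa|dv|)$, and $W'\ge kW/\rho$. Laplacian comparison shows that $\Delta^x\rho$ and $\Delta^y\rho$ both equal $2/\rho+O(\Theta\rho)$. Hence
\begin{gather*}
|\dv Y|\lesssim\Theta\rho,\qquad|\mathcal Q(dv,dv)|\lesssim|p+q||dv|+\varkappa|dv|^2,\\
|\dv(\mathcal Q\,dv)|\lesssim(\tilde r+\varkappa)|dv|+\Theta|v|.
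\end{gather*}
Put $\mathcal E:=W(\rho|q|^2+|v|^2/\rho)$. Young's inequality, \eqref{sizes} and $|dv|\lesssim|p+q|+|q|$ now give
\begin{equation}\label{first}
\dv(W\mathcal J)\ge c\varkappa\rho W|q^\perp|^2-(Cc_0+o(1))\varkappa\mathcal E.
\end{equation}

\emph{Step 3: a radial multiplier in $y$.} Let $U(\rho):=\int_0^\rho\sigma W(\sigma)\,d\sigma$, so that $U\le\rho^2W/k$. Write $n:=\nabla_y\rho$. By \eqref{veq} and \eqref{sizes},
\begin{align*}
\dv_y\big[U\big((n\cdot q)q-\tfrac12|q|^2n\big)\big]&=\tfrac12\rho W|q|^2-\rho W|q^\perp|^2+O(\mathcal E/k),\\
\dv_y\big[W|v|^2n\big]&\ge(k-1)W|v|^2/\rho-\rho W|q|^2.
\end{align*}
Let $\mathcal J'$ be the first vector field plus a quarter of the second. For large $k$ we get $\dv_y\mathcal J'\ge\mathcal E/8-\rho W|q^\perp|^2$. Since $\varkappa$ depends only on $x$, this and \eqref{first} yield
\[
\dv(W\mathcal J+c\varkappa\mathcal J')\gtrsim\varkappa\mathcal E.
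\]
The smallness required of $c_0$ is again independent of $A$.

Integrate over $\mathcal R$ against $\chi_1(x)\chi_2(|x-y|/r(x)^{9/10})$. Here $\chi_1\in C_c^\infty(\Omega_0)$ equals one near $Z_0$, and $\chi_2$ equals one on $[0,4]$ and vanishes beyond $5$. Only derivatives of the cutoff contribute to the left side. Near their support, either $x\in E$ and $K=G_2$, or $|x-y|\ge3r(x)^{9/10}$. In both cases \eqref{green} and \eqref{transfer} give $|K|\lesssim(1+\sM)r^{-3}$, and interior estimates control its derivatives. On $\mathcal R$, the quantities $r,\tilde r,\rho,\varkappa$ lie between fixed powers of $r_0$. Thus
\[
\int_{\mathcal R}\chi_1\chi_2W|K|^2\,dx\,dy\lesssim(1+\sM)^2r_0^{-C}.
\]
If $x\in Z$, $x_3=s_0$ and $C_1r_0/2\le|x-y|\le C_1r_0$, then $\chi_1\chi_2W\ge1$ within Euclidean distance $r_0$ of $(x,y)$. Interior estimates bound $K(x,y)$ at these points, and the definition of $T$ gives the result.
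\end{proof}

\section{Recovering the metric from the transfer map}\label{sec:metric}

\subsection{A pointwise decay estimate}

We now show that $m(s,R)$ decreases faster than any prescribed power of $R$, until it reaches the size of
\[
H(s,R):=\sup_{x\in Z,\ x_3\le s}\big(|h|+R|\nabla h|\big).
\]
By \eqref{psi} and \eqref{admissible}, we have $H(s,R)\le R$ when $R\ge r(s)$.

\begin{proposition}\label{prop:decay}
For each integer $J\ge1$ there are $\Lambda>1$, $C$ and $s_J>0$ such that
\[
m(s,\Lambda R)\le\Lambda^{-J}m(s+CR,R)+C\,H(s+CR,R)
\]
whenever $0\le s\le s_J$ and $C_1r(s+CR)\le R\le s_J$.
\end{proposition}

The proof rests on two facts about the flat equation. Let $\cH_j$ be the space of homogeneous harmonic polynomials of degree $j$ on $\R^3$. The first fact is a case of a formula of Smith \cite{Smi}.

\begin{lemma}\label{lem:smith}
For a function $p$ with values in $\cH_{j+1}^*$, define $(\mathcal Ap)(Q):=\sum_k\p_{x_k}[p(\p_kQ)]$ for $Q\in\cH_{j+2}$. There is a kernel $\mathcal K$, smooth off the origin, homogeneous of degree $-2$ and supported in $\{y_3\ge\frac34|y|\}$, such that $p=\mathcal K*\mathcal Ap$ whenever $p$ is supported in $\{x_3\ge0\}$.
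\end{lemma}

\begin{proof}
The complexification of $\cH_j^*$ is the part of degree $j$ of the integral domain $\C[\zeta]/(\zeta\cdot\zeta)$. The symbol of $\mathcal A$ at $\xi\in\C^3\setminus\{0\}$ is multiplication by $\xi\cdot\zeta$, so it is injective. Apply the Nullstellensatz to its maximal minors. For some $n$, and all $|\beta|=n$, we get $\p^\beta\,\mathrm{Id}=\mathcal A_\beta\mathcal A$ with $\mathcal A_\beta$ homogeneous of order $n-1$.

Averaging Taylor's formula over the rays of the cone gives $\delta_0=\sum_{|\beta|=n}\p^\beta k_\beta$. Here $k_\beta$ is smooth off the origin, homogeneous of degree $n-3$ and supported in the cone. Take $\mathcal K:=\sum\mathcal A_\beta k_\beta$.
\end{proof}

\begin{lemma}\label{lem:algebra}
Let $p:\cH_2\to\R^3$ be linear, and suppose that the matrix with columns $p(\p_kQ)$ is symmetric for every $Q\in\cH_3$. If $p$ vanishes on a nondegenerate quadratic form, then $p=0$.
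\end{lemma}

\begin{proof}
Taking $Q=(\zeta\cdot y)^3$ with $\zeta$ null, we find $p((\zeta\cdot y)^2)=a(\zeta)\zeta$ for a scalar $a$. Parametrize the null cone by $\zeta=(z_1^2-z_2^2,\,i(z_1^2+z_2^2),\,2z_1z_2)$. Then $a$ is holomorphic on $\C^2\setminus\{0\}$ and homogeneous of degree two. So it is a quadratic polynomial, that is, $a=\xi\cdot\zeta$ for some $\xi$. The polynomials $(\zeta\cdot y)^2$ span $\cH_2\otimes\C$, whence $p(Q)=\frac12(\Hess Q)\xi$. The last hypothesis gives $\xi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Write $m=m(s+CR,R)$ and $H=H(s+CR,R)\le R$. The constant $C$ is chosen last, so large that all points used below have height less than $s+CR$. The symbols $\p\,O(m)$ and $\p^2O(m)$ denote sums of first and second derivatives of functions of size $O(m)$. All error terms in the equations for $p_Q$ below vanish outside $Z$.

\emph{Step 1: moments.} Let $e_k$ be a $C^{2,\alpha}$ orthonormal frame for $\gamma_2$, close to the standard one, with dual coframe $e^k$. For $Q\in\cH_{j+1}$, let $q_{z,Q}(y)\in\R^3$ be the components, in the coframe $\theta_2(z)$, of
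\[
(\p_kQ)(\xi)\,e^k(z),\qquad\xi_l:=\langle e^l(z),y-z\rangle/R.
\]
These are all the solutions of $\Pi_2(z)\nabla_yq=0$ that are homogeneous polynomials of degree $j$ in $y-z$.

There are exact solutions $b_{z,Q}$ on $B(z,3R)$, linear in $Q$, such that $b_{z,Q}-q_{z,Q}=O(R)$, also after applying $R\p_z$ or $R\p_y$ up to twice. To construct them, freeze $e_k$ and $\theta_2$ at a point within distance $R$ of $z$. Apply Lemma \ref{lem:local} at that point to the translated polynomial, and patch with a partition of unity in $z$ at scale $R$. For $j=0$ take $b_{z,Q}=q_{z,Q}$. Since $Q$ is harmonic,
\begin{equation}\label{recenter}
R\,e_k(z)\cdot\p_zb_{z,Q}=-b_{z,\p_kQ}+O(R),\qquad R^2\gamma_2^{il}(z)\p_{z_i}\p_{z_l}b_{z,Q}=O(R).
\end{equation}
The remainders here are exact solutions in $y$, so $D$ applies to them. Put
\[
F(x,z):=(Db_{z,Q})(x),\qquad p_Q(x):=F(x,x).
\]
Let $m_j(s)$ be the supremum of $|p_Q|$ on $\{x_3\le s\}$ over unit $Q\in\cH_{j+1}$. By \eqref{transfer}, $m_0=0$.

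\emph{Step 2: equations for the moments.} For fixed $z$ we have
\begin{equation}\label{Feq}
\Pi_1\nabla_xF=-h\nabla b_{z,Q},\qquad L_1^xF=-\mathcal B_1(h\nabla b_{z,Q}).
\end{equation}
At $z=x$ this gives $R^2L_1^xF=O(H)$. If $j\ge3$, then $q_{z,Q}$ vanishes at $z$ with its first two derivatives, and the bound improves to $O(RH)$. On the diagonal, the chain rule gives
\[
F_{x_i}=\p_ip_Q-F_{z_i},\qquad F_{x_ix_l}=\p_i\p_lp_Q-\p_i(F_{z_l})-\p_l(F_{z_i})+F_{z_iz_l},
\]
where $\p_i$ acts after setting $z=x$. Use \eqref{recenter} and $|\gamma_1-\gamma_2|\lesssim R$, and move the coefficients inside the derivatives. The result is
\begin{equation}\label{moments}
R^2\p_i\p_l(\gamma_1^{il}p_Q)+2R\,\p_i(e_k^i\,p_{\p_kQ})=O(Rm)+R^2\p\,O(m)+
\begin{cases}O(H),&j\le2,\\O(RH),&j\ge3.\end{cases}
\end{equation}
We read this in two ways: as an elliptic equation for $p_Q$, and as a first order system for the moments of the preceding degree.

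\emph{Step 3: high frequencies.} Fix $x\in Z$ with $x_3\le s$, a number $n\ge1$, and $\ell:=nR$. Let $\eta$ be a mollifier supported in $B(0,\ell)$, radial for the constant metric $\gamma_1(x)$. Then $\delta_0-\eta=\gamma_1^{il}(x)\p_i\p_l\Psi$, where $\Psi$ is supported in $B(0,\ell)$ and $|\nabla^k\Psi(y)|\lesssim|y|^{-1-k}$. Test \eqref{moments} against $R^{-2}\Psi(x-\cdot)$. Freezing $\gamma_1$ at $x$ costs $O(\ell m)$, because the factor $\gamma_1(y)-\gamma_1(x)$ makes $\nabla^2\Psi$ integrable. We obtain
\begin{equation}\label{high}
|p_Q-\eta*p_Q|(x)\lesssim n\,m_{j-1}(s+\ell)+n^2(Rm+H).
\end{equation}

\emph{Step 4: low frequencies.} We claim that, for unit $Q\in\cH_{j+1}$ with $j\ge1$,
\begin{equation}\label{low}
|\eta*p_Q|(x)\lesssim m/n+(s+\ell)(m+H).
\end{equation}
Suppose first that $j\ge2$. For $Q'\in\cH_{j+2}$, equation \eqref{moments} reads
\[
\p_i(e_k^i\,p_{\p_kQ'})=O(m+H)+R\,\p\,O(m)+R\,\p^2O(m).
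\]
Freeze $e_k$ at $x$. This adds the term $\p_i[(e_k^i(x)-e_k^i)p_{\p_kQ'}]$ on the right. After a linear change of variables close to the identity, the left side becomes $\mathcal A$, applied to each of the three components of $p$. Use Lemma \ref{lem:smith} and mollify. The kernel satisfies $|\nabla^k(\eta*\mathcal K)(y)|\lesssim(|y|+\ell)^{-2-k}$. By its support, only points of height at most $s+\ell$, and within $O(s+\ell)$ of $x$, contribute. The undifferentiated term and the freezing term give $O((s+\ell)(m+H))$. The other two give $O(Rm/\ell)$. This proves \eqref{low} for $j\ge2$.

For $j=1$ we use the first equation in \eqref{Feq}. For $Q'\in\cH_3$ we have $\nabla b_{x,Q'}(x)=O(1)$, so
\[
\Pi_2\big(p_{\p_kQ'}\otimes e^k\big)=R\,\p\,O(m)+O(Rm+RH).
\]
Also $b_2^1-b_2^1(x)=R\,b_{x,Q_x}+O(R^2)$ on $B(x,R)$, where $Q_x\in\cH_2$ is nondegenerate and of class $C^1$ in $x$. Since $Db_2^1=w^1=0$, we get $p_{Q_x}(x)=O(Rm)$. Identify $p_Q$ with the covector $(p_Q)_a\theta_2^a$, written in the coframe $e^k$. Then $V_2$ becomes the space of symmetric trace-free matrices. By Lemma \ref{lem:algebra}, the linear system formed by the last two relations has a left inverse of class $C^1$ in $x$. Hence $p_Q=R\,\p\,O(m)+O(Rm+RH)$ for $Q\in\cH_2$, which implies \eqref{low}.

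\emph{Step 5: conclusion.} Together, \eqref{high} and \eqref{low} give
\[
m_j(s)\le C_j\big[n\,m_{j-1}(s+nR)+n^2H+(n^{-1}+s+n^2R)\,m\big].
\]
We argue by induction on $j$, starting from $m_0=0$, and choose $n$ large before using the hypothesis for $j-1$. It follows that for every $j$ and $\delta>0$ we have $m_j(s)\le\delta m+C_{j,\delta}H$, once $s$ and $R$ are small.

Let $b$ be a solution with $|b|\le1$ on $B(x,\Lambda R)$. By interior estimates and compactness, as $R\to0$ its rescaling is within $o(1)$, on $B(0,\Lambda/2)$, of a bounded solution of the frozen system. Expanding the latter in its Taylor series, we find on $B(x,R)$
\[
\Big|b-\sum_{j=0}^Jb_{x,Q_j}\Big|\le C_J\Lambda^{-J-1}+o(1),\qquad Q_j\in\cH_{j+1},\quad\|Q_j\|\le C_J.
\]
Therefore
\[
m(s,\Lambda R)\le C_J\sum_{j\le J}m_j(s)+\big(C_J\Lambda^{-J-1}+o(1)\big)m.
\]
We choose $\Lambda$ large, then $\delta$ small, then $C$ large and $s_J$ small.
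\end{proof}

\subsection{Letting the radius tend to zero}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Put $\beta:=\alpha/10$ and fix $J$ with $\beta J\ge N+3$. Let $0\le s\le s_1$, where $s_1$ is a small constant, and write $r=r(s)$ and $R=r^{1-\beta}$. Iterate Proposition \ref{prop:decay} from the radius $2C_1r$ up to $R$. The total shift in height is at most $CR$. Since $R\ll r^{1/2}$, we have $r(s+CR)\le2r$, so each step is allowed. With Proposition \ref{prop:poly} we get
\begin{equation}\label{iterated}
m(s,R)\lesssim(1+\sM)\,r^3+H(s+CR,R).
\end{equation}

We first bound $\sM$. Since $H(s+CR,R)\le R\le r^{9/10}$, we can fix $s_1$ so that \eqref{iterated} gives $\|D\|_{x,r(x)^{9/10}}\le\frac12(1+\sM)$ for $x_3\le s_1$. Next fix $\e_1$ so small that the radius for the pair $(0,\e_1)$ is at most $2x_3^2$ when $s_1\le x_3\le s_*$. This pair is attainable by Lemma \ref{lem:start}. If $0\le t\le s_1/2$ and $\e\le\e_1$, then in the same range
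\[
r(x)^{9/10}\ge(x_3/2)^{9/5}\ge2C_1x_3^2.
\]
There we can compute $T$ from the extension of $K$ for $(0,\e_1)$, on a fixed compact set. Hence $\sM$ is bounded independently of $(t,\e)$.

Now define $\varrho$ by $\varrho^{3+\alpha}:=\sup_{x_3\le s}|w|$. Recall that $w\in C^{3,\alpha}$ vanishes outside $Z$. Interpolation on the half-space $\{x_3\le s\}$, followed by Taylor's formula, gives $|\nabla^kw|\lesssim(\varrho+R)^{3+\alpha-k}$ on $\{x_3\le s+CR\}$ for $k\le3$. By \eqref{compare},
\[
H(s+CR,R)\lesssim(\varrho+R)^{2+\alpha}.
\]
On the other hand, \eqref{transfer} shows that $w^\mu(x)$ is the value at $x$ of $D$ applied to $b_2^\mu-b_2^\mu(x)$. This solution is $O(R)$ on $B(x,R)$. So \eqref{iterated} yields
\[
\varrho^{3+\alpha}\lesssim R\,m(s,R)\lesssim R\,(\varrho+R)^{2+\alpha}.
\]
It follows that $\varrho\lesssim R$. As $(1-\beta)(2+\alpha)\ge2+\alpha/2$, we have proved that
\begin{equation}\label{gain}
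|h|+r|\nabla h|\le Cr^{2+\alpha/2}\qquad\text{on }Z\cap\{x_3\le s_1\},
\end{equation}
with one constant for all sufficiently small attainable pairs with $t\ge0$.

Fix a small $t>0$ and let $0<\e\le t$. By \eqref{profile}, $r$ is uniformly small on $\{x_3\le2t\}$, and $\psi''\ge1$ by \eqref{psi}. So if $(t,\e)$ is attainable, \eqref{gain} gives \eqref{admissible} with $c_0/2$ in this region. Lemma \ref{lem:start} gives the same on the rest of $Z_0$. The set of $\e\in(0,t]$ for which all pairs $(t,\e')$ with $\e\le\e'\le t$ are admissible is therefore open. It is also closed, and contains $t$ by Lemma \ref{lem:start}. Hence it is all of $(0,t]$. Letting $\e\to0$ in \eqref{gain}, we conclude that $h=0$ for $x_3<t$.

Thus $V_1=V_2$ near the origin. By Section \ref{sub:frames}, $\theta_1^a=f\theta_2^a$ there for a nowhere vanishing function $f$. The forms $d\theta_j^a\wedge\theta_j^b=*_j\theta_j^a\wedge\theta_j^b$ are symmetric in $a,b$, and
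\[
d\theta_1^a\wedge\theta_1^b=f^2\,d\theta_2^a\wedge\theta_2^b+f\,df\wedge\theta_2^a\wedge\theta_2^b.
\]
The last term is antisymmetric, so $df=0$. Since $f=1$ on $E$, the coframes agree near the origin. Then $*_1\theta^a=d\theta^a=*_2\theta^a$. In dimension three the Hodge star on $1$-forms determines the metric, so $g_1=g_2$ near $0$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{remark}
We do not know the optimal regularity in Theorem \ref{thm:main}. One would like to reach Lipschitz metrics, the natural class for unique continuation, but our proof does not. Two derivatives enter through the curvature in \eqref{curvature}. The exponent $\alpha$ pays for the passage from $r$ to $r^{1-\beta}$ in \eqref{iterated}. In particular, the cases of $C^2$ and $C^{1,1}$ metrics are not settled here.
\end{remark}

\end{document}
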